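\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\oo}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ee}{\epsilon}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\pbp}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rea}{Re}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{claim}[prop]{Claim}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}

\title{\bf\Large Properness of the energy functional $E_1$ and critical metrics in an arbitrary K\"ahler class}
\author{Claude}
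\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an arbitrary K\"ahler class on a Fano manifold contains a critical metric of the Chen-Tian functional $E_1$ with positive scalar curvature if and only if $E_1$ is proper modulo automorphisms. We obtain the corresponding result for combinations of $E_1$ and the $K$-energy on general compact K\"ahler manifolds. The proof uses an extension of the formula of Pali and Li, and a priori estimates for the sixth order Euler-Lagrange equation.
\end{abstract}

\section{Introduction}

Chen and Tian \cite{CT} attached to a compact K\"ahler manifold $(M,\oo)$ of dimension $n$ the energy functionals $E_0,\dots,E_n$, of which $E_0$ is Mabuchi's $K$-energy. The first two vanish at $\oo$ and vary along a path $\oo_\vp=\oo+\pbp\vp$ according to
$$
\frac{dE_0}{dt}=-\frac1V\int_M\dot\vp\,(R_\vp-\underline R)\,\oo_\vp^n,\qquad
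\frac{dE_1}{dt}=-\frac2{nV}\int_M\dot\vp\,\big(\sigma_2(Ric_\vp)-\Delta_\vp R_\vp-\underline\sigma\big)\,\oo_\vp^n.
$$
Here $V=[\oo]^n$, $\Delta_\vp=\tr_\vp\pbp$, $R_\vp=\tr_\vp Ric_\vp$ and $\sigma_2(\eta)=\frac12((\tr_\vp\eta)^2-|\eta|_\vp^2)$. The constants $\underline R,\underline\sigma$ are the averages of $R_\vp$ and $\sigma_2(Ric_\vp)$. So the critical metrics of $E_1$ are the solutions of the sixth order equation
\begin{equation}\label{EL}
\sigma_2(Ric_\vp)-\Delta_\vp R_\vp=\underline\sigma.
\end{equation}

These functionals are well understood in the class $2\pi c_1(M)$ of a Fano manifold. Following Tian's work \cite{T97}, Song-Weinkove \cite{SW} showed that, modulo holomorphic vector fields, properness of $E_1$ characterizes the existence of a K\"ahler-Einstein metric. Pali \cite{Pa} expressed $E_1-2E_0$ through the Ricci potential, and Li \cite{Li} found the corresponding formula for every $E_k$. Rubinstein \cite{Ru} extended the properness criterion to all $E_k$ on metrics of positive Ricci curvature, and Tosatti \cite{To} proved that a solution of (\ref{EL}) in this class with $R_\vp>-n$ is K\"ahler-Einstein. In these works the critical metric comes from a Monge-Amp\`ere equation, and (\ref{EL}) itself never has to be solved.

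In a general K\"ahler class there is no such reduction. For $E_0$, the equivalence of existence and properness was conjectured by Tian, formulated modulo automorphisms by Darvas-Rubinstein \cite{DR}, and proved by Berman-Darvas-Lu \cite{BDL} and Chen-Cheng \cite{CC}. The critical metrics of $E_n$ were studied by Maschler \cite{Ma}. Critical metrics of linear combinations of the $E_k$ are examples of Dervan's $Z$-critical metrics \cite{De}, which he constructed at large volume by perturbing metrics of constant scalar curvature. As far as we know, it has remained open whether properness of $E_1$ produces a solution of (\ref{EL}) in a class that is not proportional to $c_1(M)$. We settle this question for Fano manifolds.\\

Throughout, $M$ is connected, $n\geq2$, and
$$\cP=\{\vp\in C^\infty(M,\mathbb R)\;|\;\oo_\vp>0\}.$$
We regard functionals as functions of either $\vp$ or $\oo_\vp$. Put
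$$I(\oo_\psi,\oo_\vp)=\frac1V\int_M(\vp-\psi)(\oo_\psi^n-\oo_\vp^n),\qquad
\hat I(\vp)=\inf_{g\in\Aut_0(M)}I(g^*\oo,\oo_\vp),$$
and $I(\vp)=I(\oo,\oo_\vp)$. A functional is \emph{proper modulo automorphisms} on a subset of $\cP$ if it is bounded from below there and $\hat I$ is bounded on each of its sublevel sets in that subset. Our main theorem reads as follows.

\begin{theo}\label{theo1}
Let $M$ be a Fano manifold and $[\oo]$ any K\"ahler class. The following are equivalent.
\begin{enumerate}
\item The class $[\oo]$ contains a critical metric of $E_1$ with positive scalar curvature.
\item There are $\delta,C>0$ such that $E_1\geq\delta\hat I-C$ on $\cP$.
\item $E_1$ is proper modulo automorphisms on $\{\vp\in\cP\;|\;R_\vp>0\}$.
\end{enumerate}
\end{theo}

\begin{rem}
For $[\oo]=2\pi c_1(M)$ the metric in (1) is K\"ahler-Einstein by \cite{To}, and Theorem \ref{theo1} becomes a form of the criterion of \cite{SW}. We do not decide whether the sign condition in (1) can be dropped in a general class, and we do not treat $E_k$ for $k\geq2$.
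\end{rem}

Theorem \ref{theo1} is a special case of a result on arbitrary compact K\"ahler manifolds. For $a\in\mathbb R$ set
$$\cZ_a=\frac n2(E_1+2aE_0),\qquad \gamma_\vp=Ric_\vp+a\oo_\vp,\qquad S_\vp=\tr_\vp\gamma_\vp=R_\vp+na,$$
$$Q_\vp=\sigma_2(\gamma_\vp)+aS_\vp-\Delta_\vp S_\vp,\qquad \cP_a=\{\vp\in\cP\;|\;S_\vp>0\}.$$
The average $\kappa_a$ of $Q_\vp$ depends only on $a$ and $[\oo]$. Since $Q_\vp$ differs from $\sigma_2(Ric_\vp)-\Delta_\vp R_\vp+naR_\vp$ by a constant,
\begin{equation}\label{dZ}
\frac{d\cZ_a}{dt}=\frac1V\int_M\dot\vp\,(\kappa_a-Q_\vp)\,\oo_\vp^n.
\end{equation}

\begin{theo}\label{theo2}
Let $(M,\oo)$ be a compact K\"ahler manifold with $\cP_a\neq\emptyset$ and $\kappa_a>0$. The following are equivalent.
\begin{enumerate}
\item $\cZ_a$ has a critical point in $\cP_a$.
\item There are $\delta,C>0$ such that $\cZ_a\geq\delta\hat I-C$ on $\cP$.
\item $\cZ_a$ is proper modulo automorphisms on $\cP_a$.
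\end{enumerate}
\end{theo}

\begin{rem}\label{rem2}
Both hypotheses hold if $a\geq0$ and $2\pi c_1(M)+a[\oo]$ is a K\"ahler class. Indeed, the theorems of Aubin and Yau \cite{Y} give a $\vp$ with $\gamma_\vp>0$, and $\kappa_a$ is the average of $\sigma_2(\gamma_\vp)+aS_\vp$. Taking $a=0$ gives Theorem \ref{theo1}. On any compact K\"ahler manifold we get an analytic existence criterion for the $Z$-critical equation $Q_\vp=\kappa_a$ in an explicit range of $a$, the large volume limit being $a\to\infty$. We make no claim about algebraic stability.
\end{rem}

The starting point is the idea of Li \cite{Li}: after the Ricci form is written in terms of a potential $u$, a suitable combination of the $E_k$ collapses to one integral in $u$. In Section 2 we show that in every class $\cZ_a$ is a quadratic expression in the potential $u$ of $\gamma_\vp$, and we then let $u$ vary independently of $\vp$. The main analytic ingredient is the next estimate, where $F=\log(\oo_\vp^n/\oo^n)$.

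\begin{theo}\label{theo3}
Let $\vp\in\cP$ with $\sup\vp=0$, let $\Lambda\geq1$, and let $f$ be a smooth function with $|f|\leq\Lambda$ and $\Lambda\oo+\pbp f\geq0$. Suppose that $I(\vp)\leq\Lambda$, $R_\vp\geq-\Lambda$ and
$$\sigma_2(Ric_\vp)-\Delta_\vp R_\vp\leq\Lambda(1+|R_\vp|+e^{-F})+\tr_\vp(\Lambda\oo+\pbp f).$$
Then there is a constant $C$, depending only on $(M,\oo)$ and $\Lambda$, such that
$$C^{-1}\oo\leq\oo_\vp\leq C\oo,\qquad|\vp|+|\nabla F|+|R_\vp|\leq C.$$
\end{theo}

\begin{rem}
The estimates of Chen-Cheng \cite{CC} start from a bound on the (twisted) scalar curvature. Here the upper bound on $R_\vp$ is part of the conclusion. It comes from a Bochner identity (Lemma \ref{bochner}) and a logarithmic Sobolev inequality (Lemma \ref{LS}). The use of auxiliary Monge-Amp\`ere equations as barriers is borrowed from \cite{CC} and from Guo-Phong-Sturm \cite{GPS}.
\end{rem}

Our last result is a numerical criterion. Let $\alpha([\oo])>0$ be Tian's invariant \cite{T87}, the supremum of those $\alpha$ for which $\int_Me^{-\alpha(\vp-\sup\vp)}\oo^n$ is bounded on $\cP$.

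\begin{cor}\label{cor1}
Let $M$ be Fano, and suppose that $2\pi c_1(M)-[\oo]$ and $\Lambda[\oo]-2\pi c_1(M)$ are nef. If
$$\alpha([\oo])>\frac n{n+1}+\frac n2(\Lambda^2-1),$$
then $[\oo]$ contains a solution of (\ref{EL}) with positive scalar curvature.
\end{cor}

\begin{rem}
For $\Lambda=1$ this is Tian's criterion \cite{T87} for K\"ahler-Einstein metrics.
\end{rem}

\section{A formula for $E_1$ in an arbitrary class}

In this section we derive the formula and draw two consequences from it. Traces, norms and covariant derivatives refer to $\oo_\vp$ unless another metric is indicated, and we often omit the subscript $\vp$. We write $|\nabla f|^2=f_if_{\bar i}$ in a unitary frame.

\subsection{Notation and known results}

Let $\Ent(\vp)=\frac1V\int_MF\oo_\vp^n\geq0$. For a closed real $(1,1)$-form $\beta$, let $\underline\beta$ be the average of $\tr\beta$, and define $\cJ_\beta$ by
$$\cJ_\beta(0)=0,\qquad\frac{d\cJ_\beta}{dt}=\frac1V\int_M\dot\vp\,(\tr\beta-\underline\beta)\,\oo_\vp^n.$$
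The following relations are standard (see \cite{BDL,CC}):
\begin{equation}\label{J}
|\cJ_\beta|\leq C_\beta(1+I),\quad E_0=\Ent-\cJ_{Ric_\oo},\quad
\cJ_{\oo_\psi}(\vp)=\cJ_\oo(\vp)+\frac1V\int_M\psi(\oo_\vp^n-\oo^n).
\end{equation}
The quantity $K(\oo_\psi,\oo_\vp)=\cJ_{\oo_\psi}(\vp)-\cJ_{\oo_\psi}(\psi)$ is Aubin's functional $I-J$ based at $\oo_\psi$, so that $\frac1{n+1}I\leq K\leq I$. For $0<\alpha<\alpha([\oo])$, Jensen's inequality gives
\begin{equation}\label{alpha}
\frac\alpha V\int_M(\sup\psi-\psi)\,\oo_\vp^n\leq\Ent(\vp)+C_\alpha\qquad(\vp,\psi\in\cP).
\end{equation}
We also use the following theorems.
\begin{enumerate}
\item[(a)] (Yau \cite{Y}, Ko\l odziej \cite{Ko}.) If $\varrho>0$ is smooth and $\int_M\varrho\,\oo^n=V$, there is $\psi\in\cP$ with $\oo_\psi^n=\varrho\,\oo^n$ and $\sup\psi=0$. For $r>1$, $\sup|\psi|$ is bounded in terms of $\oo$, $r$ and $\|\varrho\|_{L^r(\oo^n)}$.
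\item[(b)] (\cite[Section 1]{BBEGZ}.) If $\sup\vp=0$ and $I(\vp)\leq\Lambda$, then $\int_Me^{-k\vp}\oo^n\leq C(\oo,k,\Lambda)$ for every $k>0$. Also, $I(\oo_1,\oo_3)\leq C_n(I(\oo_1,\oo_2)+I(\oo_2,\oo_3))$ for any three metrics in $[\oo]$.
\item[(c)] (\cite[Section 2]{BBEGZ}.) A sequence of metrics $\oo_j\in[\oo]$ with bounded entropy has a subsequence along which $I(\oo_i,\oo_j)\to0$ as $i,j\to\infty$.
\item[(d)] (Chen \cite{Ch1}.) For $\vp_0,\vp_1\in\cP$ and $0<\ee\leq1$, there is a smooth path $\vp_t\in\cP$ joining them with $(\ddot\vp-|\nabla\dot\vp|^2)\oo_\vp^n=\ee\,\oo^n$. It satisfies $|\vp_t|\leq C$ and $\oo_{\vp_t}\leq C\oo$, with $C$ independent of $\ee$.
\item[(e)] (\cite{W,TWWY}.) Bounds for $|\vp|$, $\tr_\oo\oo_\vp$ and $\|F\|_{C^1}$ imply a bound for $\|\vp\|_{C^{2,\alpha}}$ for some $\alpha>0$.
\end{enumerate}

\subsection{The formula}

Let $\chi$ be a closed real $(1,1)$-form with $Ric_\oo+a\oo=\chi+\pbp h$. Write $\chi_u=\chi-\pbp u$ for a function $u$. Then
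$$\gamma_\vp=\chi_{u_\vp},\qquad u_\vp=\log\frac{\oo_\vp^n}{\oo^n}-a\vp-h.$$
For an arbitrary smooth function $u$ and $\vp\in\cP$, define
$$\cG(u,\vp)=\frac n{2V}\int_Mu\,(\chi+\chi_u)\wedge\oo_\vp^{n-1}
+\frac1V\int_0^1\!\!\int_M\vp\Big(\kappa_a\oo_{s\vp}^n-\binom n2\chi^2\wedge\oo_{s\vp}^{n-2}\Big)ds.$$

\begin{lem}\label{formula}
Along any smooth path $(u,\vp)$,
\begin{equation}\label{dG}
\frac{d\cG}{dt}=\frac1V\int_M\Big(\dot u\,\tr\chi_u+\dot\vp\,\big(\kappa_a-\sigma_2(\chi_u)\big)\Big)\oo_\vp^n.
\end{equation}
Consequently $\cZ_a(\vp)=\cG(u_\vp,\vp)-\cG(-h,0)$.
\end{lem}

\begin{proof}
We have $\pbp u\wedge(\chi+\chi_u)=\chi^2-\chi_u^2$. Integrating by parts, the derivative of the first term of $\cG$ is
$$\frac nV\int_M\dot u\,\chi_u\wedge\oo_\vp^{n-1}+\frac1V\binom n2\int_M\dot\vp\,(\chi^2-\chi_u^2)\wedge\oo_\vp^{n-2}.$$
The derivative of the second term is $\frac1V\int_M\dot\vp\,(\kappa_a\oo_\vp^n-\binom n2\chi^2\wedge\oo_\vp^{n-2})$. Since $\binom n2\eta^2\wedge\oo_\vp^{n-2}=\sigma_2(\eta)\oo_\vp^n$, we get (\ref{dG}). For $u=u_\vp$ we have $\dot u=\Delta\dot\vp-a\dot\vp$, and (\ref{dG}) becomes (\ref{dZ}).
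\end{proof}

For $[\oo]=2\pi c_1(M)$, $a=-1$ and $\chi=0$, the lemma is Pali's formula \cite{Pa}, the case $k=1$ of \cite[Theorem 1.1]{Li}.

\subsection{Two consequences}

We apply (\ref{dG}) along the paths in (d), with $u_\vp$ replaced by the solution of a linear Dirichlet problem. For the $K$-energy, the corresponding statement follows from the convexity theorem of Berman-Berndtsson \cite{BB}.

\begin{prop}\label{min}
Let $a\in\mathbb R$ and let $\beta\geq0$ be closed. A critical point $\vp_0$ of $\cZ_a+\cJ_\beta$ with $S_{\vp_0}\geq0$ minimizes this functional on $\cP$. If $\beta>0$, it is the only minimizer up to constants.
\end{prop}

\begin{proof}
Take $h=0$, let $\vp_1\in\cP$, and let $\vp_t$ be as in (d). The constants below do not depend on $\ee$. Put $t=w+\bar w$, and consider the K\"ahler form $\Omega=\oo+\pbp\vp$ on $M\times(\{0\leq t\leq1\}/\ii\mathbb Z)$. The equation in (d) gives $Ric_\Omega=Ric_\oo$ and $|dw|_\Omega^2=e^F/\ee$. By Bochner's formula for the holomorphic form $dw$, $\Delta_\Omega\log|dw|^2_\Omega$ is at least the Ricci curvature of $\Omega$ in the direction orthogonal to the slices $M\times\{w\}$. That is,
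\begin{equation}\label{lapF}
\Delta_\Omega F\geq\tr_\Omega Ric_\oo-\tr_{\vp_t}Ric_\oo.
\end{equation}
Let $u=u_{\vp_t}$, and let $U$ solve $\Delta_\Omega U=\tr_\Omega\chi$ with $U=u$ on the boundary. By uniqueness $U$ is independent of $\mathrm{Im}\,w$.

Choose $A\geq0$ with $\chi\leq(A-1)\oo$. Since $\tr_\Omega\oo\geq\tr_{\vp_t}\oo\geq ne^{-F/n}$,
$$\Delta_\Omega(U+A\vp-t^2)\leq A(n+1)-ne^{-F/n}-2e^F/\ee<0$$
for small $\ee$. Hence $U\geq-C$. Now suppose that $u-U-B\ee\,t(1-t)$ has a positive maximum, where $B>0$. It is attained at an interior point, where $F>U+a\vp\geq-C$. Since $\oo_{\vp_t}\leq C\oo$, we have $\tr_{\vp_t}\oo\leq C$ there, and (\ref{lapF}) yields
$$0\geq-\tr_{\vp_t}Ric_\oo-a(n+1)+2Be^F\geq-C+B/C.$$
This is false for a large $B$ independent of $\ee$. So $u-U\leq B\ee\,t(1-t)$, and $\dot U\geq\dot u-B\ee$ at $t=0$.

Set $y(t)=\cG(U_t,\vp_t)+\cJ_\beta(\vp_t)$. As $\vp_0$ is critical and $S_{\vp_0}\geq0$, (\ref{dG}) gives
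$$y'(0)=\frac1V\int_M(\dot U-\dot u)\,S_{\vp_0}\,\oo_{\vp_0}^n\geq-C\ee.$$
Differentiating (\ref{dG}) and integrating by parts, we find $\frac{d^2}{dt^2}\cG(U_t,\vp_t)=\ee\kappa_a+\frac1V\int_M\Xi$, where
\begin{align*}
\Xi={}&n\big(\ddot U\chi_U+\ii\partial\dot U\wedge\bar\partial\dot U\big)\wedge\oo_\vp^{n-1}
-2n(n-1)\Rea(\ii\partial\dot U\wedge\bar\partial\dot\vp)\wedge\chi_U\wedge\oo_\vp^{n-2}\\
&-\binom n2\chi_U^2\wedge\big(\ddot\vp\,\oo_\vp^{n-2}-(n-2)\ii\partial\dot\vp\wedge\bar\partial\dot\vp\wedge\oo_\vp^{n-3}\big).
\end{align*}
Let $\Gamma=\chi-\pbp U$ on the total space. Expanding the product shows that
$$\Xi\wedge\ii\,dw\wedge d\bar w=-\frac n2\,\Gamma^2\wedge\Omega^{n-1},$$
which is nonnegative because $\tr_\Omega\Gamma=0$. Moreover,
$$\frac{d^2\cJ_\beta}{dt^2}=\frac1V\int_M\Big((\ddot\vp-|\nabla\dot\vp|^2)(\tr\beta-\underline\beta)+\beta_{i\bar j}\dot\vp_{\bar i}\dot\vp_j\Big)\oo_\vp^n\geq-\ee\underline\beta.$$
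Thus $y(1)\geq y(0)-C\ee$. Since $U=u$ at both ends, letting $\ee\to0$ proves the first assertion.

If $\beta>0$, choose $\delta>0$ with $\beta'=\beta-\delta\oo_{\vp_0}\geq0$. Then $\vp_0$ is also critical for $\cZ_a+\cJ_{\beta'}$. Therefore $(\cZ_a+\cJ_\beta)(\vp_1)\geq(\cZ_a+\cJ_\beta)(\vp_0)+\delta K(\oo_{\vp_0},\oo_{\vp_1})$.
\end{proof}

\begin{cor}\label{ent}
If $0\in\cP_a$, there are $\delta,C>0$ such that $\delta\Ent\leq\cZ_a+C(1+I)$ on $\cP$.
\end{cor}

\begin{proof}
Let $\delta=\min(R_\oo+na)$ and $a'=a-\delta/n$, so that $\cZ_{a'}=\cZ_a-\delta E_0$. Let $Q'$ be the function $Q$ for the metric $\oo$ and the parameter $a'$. Solve $\Delta_\oo f=Q'-\kappa_{a'}$, and take $A$ with $\beta=A\oo+\pbp f\geq0$. Then $0$ is critical for $\cZ_{a'}+\cJ_\beta$, and Proposition \ref{min} gives $\delta E_0\leq\cZ_a+\cJ_\beta$. Now use (\ref{J}).
\end{proof}

\section{A priori estimates}

This section is devoted to Theorem \ref{theo3}. We begin with a pointwise inequality.

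\begin{lem}\label{bochner}
Let $\theta$ be a K\"ahler form with bisectional curvature at most $1$, and $G$ a smooth function. Put
$$v=e^G,\quad\Theta=\theta-\pbp G,\quad P=\theta+\ii\partial G\wedge\bar\partial G,\quad H=\tr\Theta,\quad p=\tr P.$$
Then $\pbp v=v(P-\Theta)$, and $\Psi=v(p+H)$ satisfies
\begin{equation}\label{Psi}
\Delta\Psi\geq v\big(\langle Ric-2\Theta,P\rangle+\Delta H-2\sigma_2(\Theta)\big).
\end{equation}
\end{lem}

\begin{proof}
The first assertion is immediate, and it gives
$$v^{-1}\Delta\Psi=\Delta p+\Delta H+2\Rea\big(G_{\bar i}(p+H)_i\big)+p^2-H^2.$$
Let $T=\tr\theta$, so that $p=T+|\nabla G|^2$ and $\Delta G=T-H$. Denote by $z^\alpha_i$ and $z^\alpha_{ij}$ the differential and the Hessian of the identity map $(M,\oo_\vp)\to(M,\theta)$, in unitary frames. Then $T_i=z^\alpha_{ij}\overline{z^\alpha_j}$. The Chern-Lu formula, Bochner's formula and the product rule read
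\begin{align*}
\Delta T&=|z^\alpha_{ij}|^2+\langle Ric,\theta\rangle-R^\theta_{i\bar ij\bar j},\\
\Delta|\nabla G|^2&=|G_{ij}|^2+|\theta-\Theta|^2+2\Rea\big(G_{\bar i}(T-H)_i\big)+R_{i\bar j}G_{\bar i}G_j,\\
G_{\bar i}(|\nabla G|^2)_i&=G_{ij}G_{\bar i}G_{\bar j}+(\theta-\Theta)_{i\bar j}G_{\bar i}G_j.
\end{align*}
We also have
$$|z^\alpha_{ij}+G_iz^\alpha_j+G_jz^\alpha_i|^2=|z^\alpha_{ij}|^2+4\Rea(G_{\bar i}T_i)+2T|\nabla G|^2+2\theta_{i\bar j}G_{\bar i}G_j.$$
On substituting, the terms with $\nabla H$ cancel, and
\begin{align*}
v^{-1}\Delta\Psi={}&|G_{ij}+G_iG_j|^2+|z^\alpha_{ij}+G_iz^\alpha_j+G_jz^\alpha_i|^2+T^2+|\theta|^2-R^\theta_{i\bar ij\bar j}\\
&+\langle Ric-2\Theta,P\rangle+\Delta H+|\Theta|^2-H^2.
\end{align*}
The curvature assumption gives $R^\theta_{i\bar ij\bar j}\leq T^2$, and (\ref{Psi}) follows.
\end{proof}

\noindent{\it Proof of Theorem \ref{theo3}.} All constants depend only on $(M,\oo)$ and $\Lambda$.

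\medskip
{\it Step 1. A lower bound for $F$.} Choose $A\geq1$ with $Ric_\oo\leq(A-1)\oo$. Solve $\oo_\psi^n=c\,e^{-A\vp}\oo^n$ with $\sup\psi=0$, where $c$ is the normalizing constant. By (a) and (b), $C^{-1}\leq c\leq1$ and $|\psi|\leq C$. Since $\Delta F=\tr Ric_\oo-R$,
$$\Delta(F+A\vp-\psi)\leq\Lambda+nA-\tr\oo_\psi.$$
At a minimum point of $F+A\vp-\psi$ we thus have $\tr\oo_\psi\leq C$, and so $c\,e^{-A\vp-F}\leq C$. It follows that $F+A\vp-\psi\geq-C$ everywhere. In particular
\begin{equation}\label{Flow}
F\geq-C.
\end{equation}

We will use Lemma \ref{bochner} with $t\in\{\frac14,\frac12\}$, $\lambda\geq\lambda_0$ and
$$G=tF-\lambda\vp,\qquad\theta=tRic_\oo+\lambda\oo,\qquad\Theta=tRic+\lambda\oo_\vp,\qquad H=tR+n\lambda.$$
Here $\lambda_0\geq\Lambda$ is so large that $\theta\geq\oo$ and the bisectional curvature of $\theta$, which is $O(1/\lambda)$, is at most $1$. Then $H\geq\lambda$ and $p\geq\tr\oo$, and
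\begin{equation}\label{s2}
2\sigma_2(\Theta)=t^2(R^2-|Ric|^2)+2(n-1)t\lambda R+n(n-1)\lambda^2.
\end{equation}
Set $q=\sigma_2(Ric)-\Delta R$ and $\tau=\Lambda\tr\oo+\Delta f\geq0$. Once $\lambda$ is fixed, the hypotheses and (\ref{Flow}) give
\begin{equation}\label{q}
1+|R|\leq CH,\qquad q\leq CH+\tau.
\end{equation}

\medskip
{\it Step 2. An integral estimate.} Take $t=\frac14$ and $\lambda=\lambda_0$. In this step integrals are taken against $\oo_\vp^n$. From $\Delta v=v(p-H)$ we get $\int vp=\int vH$. By the Bianchi identity $\int\langle Ric,\pbp v\rangle=\int v\Delta R$, so
$$\int v\langle Ric,P\rangle=\int v\Big(\Delta R+\frac14|Ric|^2+\lambda R\Big).$$
Integrate (\ref{Psi}), using $Ric-2\Theta=\frac12Ric-2\lambda\oo_\vp$, (\ref{s2}) and $|Ric|^2=R^2-2\Delta R-2q$. This gives
$$C\int vH\geq\int v\Big(\frac34\Delta R+\frac3{16}|Ric|^2-\frac1{16}R^2\Big)=\int v\Big(\frac38\Delta R+\frac18R^2-\frac38q\Big).$$
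Since $R\geq-\Lambda$ and $p\geq0$,
$$\int v\Delta R=\int vR(p-H)\geq-\frac14\int vR^2-C\int vH.$$
Further, $\int v\tau\leq\Lambda\int vp+\int fv(p-H)\leq3\Lambda\int vH$, so $\int vq\leq C\int vH$ by (\ref{q}). Altogether $\frac1{32}\int vR^2\leq C\int vH$, and hence $\int vH^2\leq C\int vH$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{rev}
\int v\,(|\nabla G|^2+\tr\oo+H)\leq CY,\qquad Y=\int v.
\end{equation}

\medskip
{\it Step 3. The bound for $\vp$.} We keep $t$ and $\lambda$ as in Step 2. The function $\varrho=e^{F+G}/Y$ satisfies $\int_M\varrho\,\oo^n=1$ and $\log\varrho=5G+4\lambda\vp-\log Y$. By Lemma \ref{LS} in the appendix, with $A=4\lambda$, and by (\ref{rev}),
$$\int_M\varrho\log\varrho\;\oo^n\leq C(1+\osc\vp).$$
Since $\int_Me^{-G}\varrho\,\oo^n=V/Y$, Jensen's inequality gives $\int_MG\varrho\,\oo^n\geq\log(Y/V)$. So the left side above is at least $4\log Y-4\lambda\osc\vp-C$, and
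\begin{equation}\label{Y}
\int_Me^{5F/4}\oo^n\leq Y\leq e^{C(1+\osc\vp)}.
\end{equation}
We write $|\Sigma|$ for the measure of a set $\Sigma$ with respect to $\oo^n$.

\begin{claim}\label{barrier}
There are $\delta_0,C_0>0$ with the following property. If $\Sigma\subset M$ is closed, $N\geq1$ and $N^nY^{4/5}|\Sigma|^{4/45}<\delta_0$, then some $\psi\in\cP$ satisfies $-C_0\leq\psi\leq0$ on $M$ and $\Delta(\psi-\vp)\geq n(N-1)$ on $\Sigma$.
\end{claim}

\begin{proof}
By (\ref{Y}) and H\"older's inequality, there is a smooth $\eta\geq0$, equal to $1$ on $\Sigma$, with $\|N^n\eta e^F\|_{L^{9/8}(\oo^n)}<\delta_0$. For small $\delta_0$ the integral of $N^n\eta e^F$ is less than $V$. By (a) we can solve $\oo_\psi^n=(N^n\eta e^F+c)\oo^n$ with $0<c\leq1$ and $-C_0\leq\psi\leq0$. On $\Sigma$ we have $\oo_\psi^n\geq N^n\oo_\vp^n$, so $\tr\oo_\psi\geq nN$.
\end{proof}

Let $\ell=\osc\vp$ and $\Sigma=\{\vp\leq-\ell/2\}$. By (b), $|\Sigma|\leq C_ke^{-k\ell/2}$ for every $k$. Fixing $k$ large, (\ref{Y}) gives $Y^{4/5}|\Sigma|^{4/45}\leq Ce^{-\ell}$. So either $\ell\leq C$, or Claim \ref{barrier} applies with $N=2$. In the second case the maximum of $\psi-\vp$ is attained outside $\Sigma$, whence $\ell-C_0\leq\ell/2$. In both cases
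$$|\vp|\leq C,\qquad Y\leq C.$$
Also $\int_M|\nabla\vp|^2\oo_\vp^n=-\int_M\vp\,\Delta\vp\;\oo_\vp^n\leq n\ell V$. Together with (\ref{Flow}) and (\ref{rev}), this gives
\begin{equation}\label{L1}
\int_M\big(|\nabla F|^2+|\nabla\vp|^2+\tr\oo+|R|\big)\,\oo_\vp^n\leq C.
\end{equation}

\medskip
{\it Step 4. The pointwise bounds.} Now take $t=\frac12$, and fix $\lambda\geq\lambda_0$ so large that $\osc(f-\Lambda\vp)\leq\lambda/2$. The symbols $G,v,p,H,\Psi$ refer to these values, while $Y$ is unchanged. Since $Ric-2\Theta=-2\lambda\oo_\vp$, the relations (\ref{Psi}), (\ref{s2}) and (\ref{q}) imply
$$\Delta\Psi\geq-C\Psi-\frac12vq\geq-C'\Psi-\frac12v\tau.$$
Let $m=\max\Psi$. We have $\lambda v\leq\Psi\leq m$ and $0\leq\tau=\Delta(f-\Lambda\vp)+n\Lambda$. Therefore
$$\Delta W\geq-C_1,\qquad W=\frac\Psi m+\frac{f-\Lambda\vp}{2\lambda}.$$
Fix $\ee>0$ with $\ee(C_0+\ell)\leq\frac14$, and then $N$ with $\ee n(N-1)>C_1$. Let $\Sigma=\{\Psi\geq m/2\}$. If Claim \ref{barrier} applied to $\Sigma$ and $N$, the function $W+\ee(\psi-\vp)$ would attain its maximum in $\Sigma$, where its Laplacian is positive. This is impossible, so $|\Sigma|\geq C^{-1}$.

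On the other hand $e^{F/2}\leq Ce^F$ by (\ref{Flow}), so (\ref{L1}) gives $\int_M\Psi\,\oo^n\leq C$. Hence $m\leq C$. This bounds $v$, and therefore $F$, from above. With (\ref{Flow}) it also bounds $\tr\oo$, $|\nabla G|$ and $R$. The bounds on $F$ and $\tr\oo$ give $C^{-1}\oo\leq\oo_\vp\leq C\oo$. Then $\vp$ and $\Delta_\oo\vp$ are bounded, so $|\nabla\vp|\leq C$, and finally $|\nabla F|\leq C$. \hfill$\square$

\section{Applications of the formula and the estimates}

We now prove Theorem \ref{theo2}, which contains Theorem \ref{theo1} by Remark \ref{rem2}, and then Corollary \ref{cor1}. By (b), the three conditions in Theorem \ref{theo2} do not depend on the choice of $\oo$ in its class. In Sections 4.1--4.3 we therefore assume $0\in\cP_a$ and $\kappa_a>0$, and we write $\cZ=\cZ_a$.

\subsection{The twisted equation}

Consider the equation
\begin{equation}\label{tw}
\cL(\vp):=\kappa+\tr\beta+\frac\nu{\oo_\vp^n}-Q_\vp-bS_\vp=0,
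\end{equation}
where $\kappa>0$ and $b\geq0$ are constants, $\beta\geq0$ is a closed $(1,1)$-form, and $\nu\geq0$ is a smooth $(n,n)$-form. Twisting by $\beta$ follows Chen's continuity path \cite{Ch2}. Twisting by a volume form appears in \cite{BB} and in Sha's work on positive scalar curvature \cite{Sha}.

\begin{lem}\label{hess}
At a solution of (\ref{tw}), the linearization $\cL'$ satisfies, for real $\psi$,
$$\int_M\psi\,\cL'(\psi)\,\oo_\vp^n=\int_M\Big(|B|^2+(S+b)|\psi_{jk}|^2+\beta_{i\bar j}\psi_{\bar i}\psi_j\Big)\oo_\vp^n+\int_M|\nabla\psi|^2\nu,$$
where $B_{\bar j}=\psi_{\bar j\bar k,k}=(\Delta\psi)_{\bar j}+R_{k\bar j}\psi_{\bar k}$.
\end{lem}

\begin{proof}
For a scalar quantity $y$ depending on $\vp$, let $y'$ be its variation in the direction $\psi$, and put $Dy=y'-\psi_{\bar k}y_{,k}$. At a solution $D\cL=\cL'(\psi)$. The variation of $R_{i\bar j}$ is
$$-(\Delta\psi)_{i\bar j}=-B_{\bar j,i}+R_{i\bar j,k}\psi_{\bar k}+R_{k\bar j}\psi_{i\bar k}.$$
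Taking into account the variation of the inverse metric, we get
\begin{gather*}
DR=-B_{\bar j,j},\qquad D\sigma_2(Ric)=-(R\delta_{ij}-R_{j\bar i})B_{\bar j,i},\\
D(\Delta R)=(R_{,k}\psi_{\bar k\bar j})_{,j}-\Delta(B_{\bar j,j}),\\
D(\tr\beta)=-(\beta_{k\bar j}\psi_{\bar k})_{,j},\qquad D\Big(\frac\nu{\oo_\vp^n}\Big)=-\Big(\frac\nu{\oo_\vp^n}\psi_{\bar k}\Big)_{,k}.
\end{gather*}
The tensor $R\delta_{ij}-R_{j\bar i}$ is divergence free. Integrating by parts against $\oo_\vp^n$,
\begin{align*}
-\int\psi\,D\sigma_2(Ric)&=\int(R_{j\bar i}\psi_i-R\psi_j)B_{\bar j},\\
\int\psi\,D(\Delta R)&=\int R|\psi_{jk}|^2+\int\big(R\psi_j+(\Delta\psi)_j\big)B_{\bar j},\\
-(na+b)\int\psi\,DR&=(na+b)\int|\psi_{jk}|^2.
\end{align*}
The sum of these is $\int(|B|^2+(S+b)|\psi_{jk}|^2)$. The terms with $\beta$ and $\nu$ need one more integration by parts.
\end{proof}

\begin{lem}\label{cpt}
Let $\vp_j\in\cP_a$, with $\sup\vp_j=0$ and $I(\vp_j)$ bounded, solve (\ref{tw}) with data $(\kappa_j,b_j,\beta_j+\pbp f_j,\nu_j)$. Suppose that $(\kappa_j,b_j,\beta_j,\nu_j)$ converges smoothly to $(\kappa,b,\beta,\nu)$ with $\kappa>0$, and that $f_j\to0$ uniformly. Then a subsequence converges in $C^3$ to a solution $\vp\in\cP_a$ of (\ref{tw}) with the limit data. If all $f_j$ vanish, the convergence is smooth.
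\end{lem}

\begin{proof}
Theorem \ref{theo3} applies with a uniform $\Lambda$, so by (e) the $\vp_j$ are bounded in $C^{2,\alpha}$. They solve the system
\begin{gather*}
\oo_\vp^n=e^F\oo^n,\qquad\Delta F=\tr Ric_\oo+na-S,\\
\Delta(S+f_j)=\sigma_2(Ric_\oo+a\oo_\vp-\pbp F)+(a+b_j)S-\kappa_j-\tr\beta_j-\nu_j/\oo_\vp^n.
\end{gather*}
The second equation bounds $F$ in $W^{2,r}$ for all $r<\infty$. Then the first bounds $\vp_j$ in $C^{3,\alpha}$, and the third bounds $S+f_j$ in $W^{2,r}$. Along a subsequence $\vp_j$ converges in $C^3$ and $S$ converges uniformly. By the second equation $F$ then converges strongly in $W^{2,r}$, and we can pass to the limit in the third. Applying the Schauder estimates to the three equations in turn shows that the limit is smooth, and gives uniform bounds on all derivatives if $f_j=0$.

The limit has $S\geq0$ and $\beta\geq0$. At a minimum point of $S$, (\ref{tw}) gives $0<\kappa\leq\frac12S^2+(a+b)S$. Hence $S>0$.
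\end{proof}

\begin{prop}\label{solve}
Suppose that $\cZ$ is bounded from below on $\cP_a$, and let $s_1=\kappa_a/(2n)$. For every K\"ahler form $\beta\in[\oo]$ and $0<s\leq s_1$, there is a unique metric $\Pi_s(\beta)=\oo_\vp$ with $\vp\in\cP_a$ and
\begin{equation}\label{Pi}
Q_\vp=\kappa_a-ns+s\tr\beta.
\end{equation}
It minimizes $\cZ+sK(\beta,\cdot)$ on $\cP$ and depends continuously on $(s,\beta)$ in the smooth topology.
\end{prop}

\begin{proof}
Since $0\in\cP_a$, we can choose $b>0$ so large that
$$\nu=(Q_0+bS_0-\kappa_a+ns-s\tr_\oo\beta)\,\oo^n>0.$$
For $r\in[0,1]$ let $\cL_r$ be the operator (\ref{tw}) with data $(\kappa_a-ns,rb,s\beta,r\nu)$. Then $\cL_1(0)=0$, and $\int_M\cL_r(\vp)\oo_\vp^n=0$ for all $r$ and $\vp$. Let $\mathcal T$ be the set of $r$ for which $\cL_r=0$ has a solution in $\cP_a$ with $\cZ+s\cJ_\beta\leq0$. It contains $1$. On such solutions $\cJ_\beta$ is bounded from above, so $I$ is bounded. Thus $\mathcal T$ is closed by Lemma \ref{cpt}.

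Consider the map $\vp\mapsto\cL_r(\vp)\oo_\vp^n$, from $C^{6,\alpha}$ potentials modulo constants to $C^\alpha$ forms of integral zero. At a solution in $\cP_a$ its linearization is elliptic with leading part $-\Delta^3$. By Lemma \ref{hess}, the kernels of this operator and of its adjoint consist of constants, so it is invertible. The solution therefore extends to a smooth family for nearby $r$. Put $\psi=d\vp/dr$. Since $\cL_r$ is affine in $r$, we have $\cL_0=-r\,\partial_r\cL_r=r\cL_r'(\psi)$ along the family. Hence
$$\frac d{dr}(\cZ+s\cJ_\beta)=\frac1V\int_M\psi\,\cL_0\,\oo_\vp^n=\frac rV\int_M\psi\,\cL_r'(\psi)\,\oo_\vp^n\geq0.$$
So with each $r>0$ the set $\mathcal T$ contains all slightly smaller numbers, and $0\in\mathcal T$. This solves (\ref{Pi}). Minimality and uniqueness follow from Proposition \ref{min}. Continuity follows from uniqueness and the implicit function theorem.
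\end{proof}

By uniqueness, $\Pi_s(g^*\beta)=g^*\Pi_s(\beta)$ for $g\in\Aut_0(M)$.

\subsection{On the existence of critical metrics}

\noindent{\it Proof of Theorem \ref{theo2}, (3)$\Rightarrow$(1).} Automorphisms are handled along the lines of \cite{CC}. Let $\oo_s=\Pi_s(\oo)$. For every metric $\oo'$ in the class,
$$\cZ(\oo_s)+sK(\oo,\oo_s)\leq\cZ(\oo')+sK(\oo,\oo').$$
Choosing $\oo'$ with $\cZ(\oo')$ close to $\inf_{\cP_a}\cZ$, we see that $sI(\oo,\oo_s)\to0$ as $s\to0$. Choosing $\oo'=\oo$, we get $\cZ(\oo_s)\leq0$. By properness there are $g_s\in\Aut_0(M)$ with $I(\oo,g_s^*\oo_s)\leq C$.

Write $g_s^*\oo=\oo+\pbp\psi_s$ with $\sup\psi_s=0$. By (b), $I(\psi_s)\leq C(1+I(\oo,\oo_s))$. Green's formula for $\oo$ and for the isometric metric $g_s^*\oo$ gives
$$\sup\psi_s\leq\frac1V\int_M\psi_s\,\oo^n+C,\qquad\inf\psi_s\geq\frac1V\int_M\psi_s\,(g_s^*\oo)^n-C.$$
So $\osc\psi_s\leq I(\psi_s)+2C$, and $s\psi_s\to0$ uniformly. The metric $g_s^*\oo_s$ solves (\ref{tw}) with data $(\kappa_a-ns,0,s\oo+\pbp(s\psi_s),0)$. By Lemma \ref{cpt}, a subsequence converges to a solution of $Q_\vp=\kappa_a$ in $\cP_a$. \hfill$\square$

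\subsection{On the properness of $\cZ_a$}

The implication (2)$\Rightarrow$(3) is trivial. For the remaining one we use the twisted equation much as Tian \cite{T97} used the continuity method. The idea of locating minimizing sequences by perturbing with $\cJ_\beta$ comes from \cite{BDL}.

\medskip
\noindent{\it Proof of Theorem \ref{theo2}, (1)$\Rightarrow$(2).} Let $\cC$ be the set of critical metrics with $S>0$. We may assume $\oo\in\cC$. By Proposition \ref{min}, $\cZ\geq0$ on $\cP$, so Proposition \ref{solve} applies. Comparison with $\oo$ gives $K(\beta,\Pi_s\beta)\leq K(\beta,\oo)$, and therefore $I(\oo,\Pi_s\beta)\leq CI(\oo,\beta)$. Lemma \ref{cpt} now shows:
\begin{quote}
$(*)$ If $\beta$ ranges over a set of K\"ahler forms that is compact in $C^\infty$, the metrics $\Pi_s(\beta)$ form a relatively compact set in $C^\infty$, and their limit points as $s\to0$ lie in $\cC$.
\end{quote}

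\begin{claim}\label{orbit}
$\cC$ is the $\Aut_0(M)$-orbit of $\oo$.
\end{claim}

\begin{proof}
Let $\oo'\in\cC$, and use potentials of mean zero with respect to $\oo'$. By Lemma \ref{hess}, the kernel of the linearized equation lies in the finite dimensional space $\mathfrak h$ of real functions of mean zero with $\psi_{jk}=0$. By the inverse function theorem, the orthogonal projection to $\mathfrak h$ is injective on the critical potentials near $0$. For small $\psi\in\mathfrak h$, pull $\oo'$ back by the time one flow of $\Rea\nabla^{1,0}\psi$. This gives a critical potential $\psi+O(|\psi|^2)$, and the projections of these potentials cover a neighborhood of $0$ in $\mathfrak h$. So the orbits are open in $\cC$.

Now put $\beta_r=(1-r)\oo+r\oo'$ for $r\in[0,1]$. For each $s$, the path $r\mapsto\Pi_s(\beta_r)$ joins $\oo$ to $\oo'$. By $(*)$, a subsequence of these paths converges in the Hausdorff sense, as $s\to0$, to a connected subset of $\cC$. Hence $\oo$ and $\oo'$ lie in the same orbit.
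\end{proof}

Thus $\hat I=\inf_{\oo'\in\cC}I(\oo',\cdot)$. By (b), this infimum can locally be restricted to a set $\{\oo'\in\cC\;|\;I(\oo,\oo')\leq C\}$, which is compact by Lemma \ref{cpt}. So $\hat I$ is continuous in the smooth topology.

\begin{claim}\label{gap}
There is $s_0\in(0,s_1]$ such that $\hat I(\Pi_{s_0}\beta)\leq1$ for all K\"ahler forms $\beta\in[\oo]$.
\end{claim}

\begin{proof}
For fixed $\beta$, $\hat I(\Pi_s\beta)$ is continuous in $s$ and tends to $0$ with $s$. If the claim fails, there are therefore $s_j\to0$ and $\beta_j$ such that $\oo_j=\Pi_{s_j}(\beta_j)$ has $\hat I(\oo_j)=1$. Moving $\beta_j$ by automorphisms, we may assume $I(\oo,\oo_j)\leq2$. Write $\beta_j=\oo_{\psi_j}$ with $\sup\psi_j=0$. By minimality, (\ref{J}), $\cJ_\oo\geq0$ and (\ref{alpha}),
$$0\leq\cZ(\oo_j)\leq-s_j\cJ_{\beta_j}(\oo_j)\leq\frac{s_j}V\int_M(-\psi_j)\,\oo_j^n\leq Cs_j(1+\Ent(\oo_j)).$$
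With Corollary \ref{ent}, this shows that $\Ent(\oo_j)$ is bounded and $\cZ(\oo_j)\to0$. By (c) we may assume that $\ee_i=\limsup_jK(\oo_i,\oo_j)$ tends to $0$. For fixed $i$ and $s$, minimality and $\cZ\geq0$ give
$$sK(\oo_i,\Pi_s\oo_i)\leq\cZ(\oo_j)+sK(\oo_i,\oo_j).$$
Letting $j\to\infty$ we get $K(\oo_i,\Pi_s\oo_i)\leq\ee_i$. Letting $s\to0$ and using $(*)$, we get $\hat I(\oo_i)\leq(n+1)\ee_i$. This contradicts $\hat I(\oo_i)=1$.
\end{proof}

Let $\beta\in[\oo]$ be any K\"ahler form. Compare the values of $\cZ+s_0K(\beta,\cdot)$ at $\beta$ and at its minimizer. Using (b) and Claim \ref{gap}, we obtain
$$\cZ(\beta)\geq s_0K(\beta,\Pi_{s_0}\beta)\geq\frac{s_0}{n+1}I(\beta,\Pi_{s_0}\beta)\geq\frac{s_0}{n+1}\big(C_n^{-1}\hat I(\beta)-1\big).$$
This is (2). \hfill$\square$

\subsection{On the $\alpha$-invariant criterion}

\noindent{\it Proof of Corollary \ref{cor1}.} After scaling $[\oo]$ down slightly and increasing $\Lambda$ slightly, the two nef classes contain K\"ahler forms $\eta_1,\eta_2$. Take $\oo=(\eta_1+\eta_2)/(\Lambda-1)$ as the reference metric and $\chi=\oo+\eta_1\in2\pi c_1(M)$. Then $\oo\leq\chi\leq\Lambda\oo$, and $\kappa_0\leq\binom n2\Lambda^2$.

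Let $\sup\vp=0$ and $m_j=\frac1V\int_M(-\vp)\oo_\vp^j\wedge\oo^{n-j}$. Integration by parts gives $0\leq m_0\leq\dots\leq m_n$, and
$$m_n-m_{n-1}=\frac1V\int_M\ii\partial\vp\wedge\bar\partial\vp\wedge\oo_\vp^{n-1},\qquad I(\vp)=m_n-m_0.$$
By Lemma \ref{formula} with $a=0$ and $u=F-h$,
$$E_1\geq\frac1V\int_M(\ii\partial u\wedge\bar\partial u+2u\chi)\wedge\oo_\vp^{n-1}-\Lambda^2\frac{n-1}{n+1}\sum_{j=0}^nm_j+\sum_{j=0}^{n-2}m_j-C.$$
Let $\zeta(u)=\min(u,\Lambda u)$. Then $u\chi\geq\zeta(u)\oo$, and
$$\int_M\zeta(u)\,\oo\wedge\oo_\vp^{n-1}=\int_M\zeta(u)\,\oo_\vp^n+\int_M\zeta'(u)\,\ii\partial u\wedge\bar\partial\vp\wedge\oo_\vp^{n-1}.$$
Since $Fe^F\geq-1$, the first integral on the right is at least $V\Ent(\vp)-C$. Completing the square in $\partial u$, we find
$$E_1\geq2\Ent-\Lambda^2X+\sum_{j=0}^{n-2}m_j-C,\qquad X=m_n-m_{n-1}+\frac{n-1}{n+1}\sum_{j=0}^nm_j.$$
We have $X\leq nm_n$ and $X-\sum_{j\leq n-2}m_j\leq\frac{2n}{n+1}m_n$. By (\ref{alpha}), for every $0<\alpha<\alpha([\oo])$,
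$$E_1\geq\Big(2\alpha-\frac{2n}{n+1}-n(\Lambda^2-1)\Big)m_n-C.$$
So $E_1\geq\delta I-C$ for some $\delta>0$, and Theorem \ref{theo1} applies. \hfill$\square$

\appendix
\section{A logarithmic Sobolev inequality}

The following inequality was used in Step 3 of the proof of Theorem \ref{theo3}. Its constant depends on the metric $\oo_\vp$ only through the oscillation of $\vp$, and does so linearly.

\begin{lem}\label{LS}
For $A\geq0$ there is $C=C(M,\oo,A)$ such that, for all $\vp\in\cP$ and all smooth $\varrho>0$ with $\int_M\varrho\,\oo^n=1$,
$$\int_M\varrho\log\varrho\;\oo^n\leq C(1+\osc\vp)\int_M\Big(1+\tr_\vp\oo+|\nabla(\log\varrho-A\vp)|_\vp^2\Big)\varrho\,\oo^n.$$
\end{lem}

\begin{proof}
We first work in one variable, with the Euclidean metric and Lebesgue measure. Let $D_r=\{|z|<r\}$. Let $\phi$ be smooth on $D_4$, with $\Delta\phi>0$ and $0\leq\phi\leq\ell$, where $\ell\geq1$. For a Lipschitz function $y\geq0$ with compact support in $D_1$, put
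$$w=e^{A\phi/2},\qquad\mathcal D(y)=\int\frac{|\nabla y|^2}{\Delta\phi}\,w^2.$$

\begin{claim}\label{A1}
For $0<r\leq\frac12$,
$$\int y^2w^2\leq\frac{C\ell}{\log(1/r)}\,\mathcal D(y)+\frac C{r^2}\,|\{y>0\}|\int y^2w^2.$$
\end{claim}

\begin{proof}
As $\log w$ is subharmonic, the theorem of Beckenbach-Rad\'o \cite{BR} gives $4\pi\int_Uw^2\leq(\int_{\partial U}w)^2$ for smooth Jordan domains $U\Subset D_4$. Filling in holes and summing over components extends this to all smooth open sets $U\Subset D_4$. By the coarea formula,
\begin{equation}\label{sob}
4\pi\int y^2w^2\leq\Big(\int|\nabla y|\,w\Big)^2.
\end{equation}
Choose smooth $\eta_j\geq0$ with $\sum\eta_j^2=1$ on $D_1$ and $|\nabla\eta_j|\leq C/r$. We take them supported in discs $B_j$ of radius $r$, with centers in $D_2$ and bounded overlap. Jensen's formula on the concentric unit disc gives $\int_{B_j}\Delta\phi\leq2\pi\ell/\log(1/r)$. Applying (\ref{sob}) to $\eta_jy$ and using the Cauchy-Schwarz inequality,
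$$\int\eta_j^2y^2w^2\leq\frac{C\ell}{\log(1/r)}\int\eta_j^2\frac{|\nabla y|^2}{\Delta\phi}w^2+\frac C{r^2}\,|\{y>0\}|\int_{B_j}y^2w^2.$$
Now sum over $j$.
\end{proof}

\begin{claim}\label{A2}
If $\int y^2w^2=1$, then $\int y^2w^2\log(y^2w^2)\leq C\ell\,(1+\mathcal D(y))$.
\end{claim}

\begin{proof}
We use the usual dyadic truncation $y_k=\min((y-2^k)_+,2^k)$. Since $w\geq1$, we have $|\{y_k>0\}|\leq4^{-k}$. Apply Claim \ref{A1} to $y_k$ with $r=2^{-k/2}$. For $k$ larger than an absolute constant $k_0$ the last term is absorbed, and
$$k\,4^k\int_{\{y\geq2^{k+1}\}}w^2\leq k\int y_k^2w^2\leq C\ell\,\mathcal D(y_k).$$
Since $\sum_k\mathcal D(y_k)\leq\mathcal D(y)$, summing over $k>k_0$ gives $\int y^2w^2\log y^2\leq C+C\ell\,\mathcal D(y)$. It remains to note that $\log w^2\leq A\ell$.
\end{proof}

Let $dm$ be normalized Lebesgue measure on the polydisc $D_1^n$. We use the tensorization property of entropy \cite[Proposition 5.6]{Le}. It says that for $g\geq0$, the quantity $\int g\log(g/\int g\,dm)\,dm$ is at most the sum over $i$ of the same quantity formed in the variable $z_i$ alone and integrated over the other variables. Let $\phi$ be smooth and strictly plurisubharmonic on $D_4^n$ with $0\leq\phi\leq\ell$. Let $g=y^2e^{A\phi}$, with $y\geq0$ smooth and compactly supported in $D_1^n$. For each $i$ we have $|\partial_iy|^2/\phi_{i\bar i}\leq|\nabla y|^2_{\pbp\phi}$. So Claim \ref{A2}, applied on each coordinate line, gives
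\begin{equation}\label{poly}
\int g\log\frac g{\int g\,dm}\,dm\leq C\ell\int\big(y^2+|\nabla y|^2_{\pbp\phi}\big)e^{A\phi}\,dm.
\end{equation}

Finally, fix finitely many charts $D_4^n$ on $M$, on whose closures $\oo$ has smooth potentials $\phi_j$. Fix smooth $\eta_j\geq0$, compactly supported in the corresponding $D_1^n$, with $\sum\eta_j^2=1$. In the $j$th chart apply (\ref{poly}) with $g=\eta_j^2\varrho$, $\phi=\vp+\phi_j+\mathrm{const}$ and $\ell=C(1+\osc\vp)$. Then $\int g\,dm\leq C$ and
$$|\nabla y|_\vp^2\,e^{A\phi}\leq C\varrho\,\big(\tr_\vp\oo+|\nabla(\log\varrho-A\vp)|_\vp^2\big).$$
Since $g\log g\geq-1$ and $dm$ is comparable to $\oo^n$, the integral $\int_M\eta_j^2\varrho\log_+(\eta_j^2\varrho)\,\oo^n$ is bounded by the right side of the asserted inequality. As $\eta_j^2\varrho\log\varrho\leq\eta_j^2\varrho\log_+(\eta_j^2\varrho)+\varrho$, summing over $j$ completes the proof.
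\end{proof}

\end{document}
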